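\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\let\rel\mathbf
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\Sphere}{\mathcal S}
\newcommand{\NP}{\textsf{\upshape NP}}
\newcommand{\coNP}{\textsf{\upshape coNP}}
\DeclareMathOperator{\PCSP}{PCSP}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Long odd cycles and lattices in promise graph homomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Krokhin, Opr\v{s}al, Wrochna, and \v{Z}ivn\'y proved that 3-colouring stays \NP-hard on graphs that map to a fixed odd cycle. We determine how long this cycle can be in terms of the number $N$ of vertices of the input. The problem is \NP-hard for cycles of length $N^{1/4-\varepsilon}$, for every $\varepsilon>0$. The exponent $1/4$ is optimal unless $\NP=\coNP$. Both statements hold for every target graph in their topological hardness theorem. Between the exponents $1/4$ and $1/2$, the problem is still at least as hard as approximating the shortest vector of a lattice within a polynomial factor. The \NP-hardness proof is deterministic and does not use the PCP theorem.
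\end{abstract}

\maketitle

\section{Introduction}

For graphs $\rel H$ and $\rel G$ with a homomorphism $\rel H\to\rel G$, the promise graph homomorphism problem $\PCSP(\rel H,\rel G)$ asks us to tell inputs $\rel I$ with $\rel I\to\rel H$ from inputs with $\rel I\not\to\rel G$. Brakensiek and Guruswami~\cite{BG} conjectured that it is \NP-hard whenever both graphs are loopless and non-bipartite. Krokhin, Opr\v{s}al, Wrochna, and \v{Z}ivn\'y proved this for $\rel G=\rel K_3$ and, more generally, under the following topological condition (see Section~\ref{sec:prelim} for definitions).

\begin{theorem}[{\cite[Theorems 1.3 and 1.4]{KOWZ}}]\label{thm:kowz}
Suppose that $\rel G$ is loopless and non-bipartite, and that $|\Hom(\rel K_2,\rel G)|$ has a $\ZZ_2$-map to the circle $\Sphere^1$. Then $\PCSP(\rel H,\rel G)$ is \NP-hard for every non-bipartite $\rel H\to\rel G$.
\end{theorem}

The essential case is that of an odd cycle $\rel H=\rel C_k$, and the promise gets stronger as $k$ grows. It cannot be strengthened indefinitely: an $N$-vertex graph whose odd cycles are all longer than a suitable constant times $\sqrt N$ is always 3-colourable~\cite{KST}. So hardness stops somewhere between constant length and length $\sqrt N$. We show that \NP-hardness stops at $N^{1/4}$.

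\subsection*{Related work}

For fixed cycles, Avvakumov, Filakovsk\'y, Opr\v{s}al, Tasinato, and Wagner~\cite{AFOTW} extended Theorem~\ref{thm:kowz} to $\rel G=\rel K_4$. For $\rel H=\rel K_3$, hardness with any constant number of colours follows from the 4-to-1 theorem of Fei, Minzer, and Wang~\cite{FMW}, and a version for independent sets is proved in~\cite{OAI1}. Barto and Kozik~\cite{BK} removed the PCP theorem from the hardness criterion behind Theorem~\ref{thm:kowz}. In all these results $\rel H$ is fixed. The reduction in~\cite{KOWZ} is assembled from direct powers of $\rel C_k$ whose exponent grows with $k$, so it does not reach cycles of polynomial length.

Our proofs connect the question to lattices. In the $\ell_\infty$ norm and dimension $r$, Dinur~\cite{Dinur} proved that the closest vector problem is \NP-hard to approximate within $r^{\Omega(1/\log\log r)}$. Peikert~\cite{Peikert}, extending work of Aharonov and Regev~\cite{AR}, placed approximation within $O(\sqrt{r\log r})$ in \coNP. Hardness of the Euclidean closest vector problem within a fixed power of $r$ was obtained by OpenAI~\cite{OAI2}, using linear constraints on power sums of Reed--Solomon evaluations. We take the idea of using power sums from that work and combine it with the encoding of Parvaresh and Vardy~\cite{PV}. We need a nearly optimal gap in terms of the size of a sparse system of equations, and not only its dimension, so we prove this step from scratch.

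\subsection*{Our contributions}

For a function $k(N)$, let $\PCSP(\rel C_{k(N)},\rel G)$ be the following problem. An $N$-vertex graph $\rel I$ is a \textsc{yes}-instance if $\rel I\to\rel C_\ell$ for some odd $\ell\ge k(N)$, and a \textsc{no}-instance if $\rel I\not\to\rel G$. Our functions tend to infinity, and we ignore the finitely many $N$ for which the two cases overlap. \NP-hardness always refers to deterministic polynomial-time many-one reductions.

\subsubsection*{Hardness}

\begin{theorem}\label{thm:K3}
For every $\varepsilon\in(0,1/4)$, $\PCSP(\rel C_{N^{1/4-\varepsilon}},\rel K_3)$ is \NP-hard.
\end{theorem}

This is a special case of the following strengthening of Theorem~\ref{thm:kowz}.

\begin{theorem}\label{thm:main}
Let $\rel G$ be as in Theorem~\ref{thm:kowz}. For every $\varepsilon\in(0,1/4)$, $\PCSP(\rel C_{N^{1/4-\varepsilon}},\rel G)$ is \NP-hard.
\end{theorem}

The main examples of such targets in~\cite{KOWZ} are the circular cliques $\rel K_{p/q}$ with $2<p/q<4$ and the square-free graphs. One reduction handles all of them at once, regardless of their size. We write $\chi_c$ for the circular chromatic number.

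\begin{corollary}\label{cor:circ}
For every $\varepsilon\in(0,1/4)$, it is \NP-hard to distinguish $N$-vertex graphs with $\chi_c\le 2+N^{-1/4+\varepsilon}$ from those that have $\chi_c\ge4$ and map to no square-free graph.
\end{corollary}

\subsubsection*{Optimality}

A promise problem is in \coNP{} if some language in \NP{} contains all its \textsc{no}-instances and none of its \textsc{yes}-instances.

\begin{theorem}\label{thm:conp}
For every non-bipartite graph $\rel G$ there is a constant $c$ such that $\PCSP(\rel C_{cN^{1/4}\log^2N},\rel G)$ is in \coNP. In particular, it is not \NP-hard unless $\NP=\coNP$.
\end{theorem}

It would be surprising if \coNP{} could be replaced with polynomial time, as the next theorem shows.

\begin{theorem}\label{thm:svp}
Let $\rel G$ be as in Theorem~\ref{thm:kowz}.
\begin{enumerate}
\item If $\PCSP(\rel C_{N^{1/2-\varepsilon}},\rel G)$ is solvable in polynomial time for some $\varepsilon\in(0,1/2)$, then so is the gap version of the shortest vector problem, with a gap polynomial in the input length.
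\item There is a constant $c$ such that every $N$-vertex graph with no odd cycle shorter than $cN^{1/2}\log^{3/2}N$ maps to $\rel G$.
\end{enumerate}
\end{theorem}

The exponent $1/4$ arises as follows. The winding number of a closed walk can store an integer, and a disc made of about $k^2$ squares can enforce a linear equation between such integers. Replacing $\rel C_k$ with $\rel K_3$ lets the integers grow by a factor of about $k$. For systems of $M$ equations, we show that a gap of almost $\sqrt M$ in the size of solutions is \NP-hard. Thus $M\approx k^2$ and $N\approx Mk^2\approx k^4$. Conversely, we compress an arbitrary input graph to a lattice of dimension about $N/k^2$.

\subsubsection*{The organisation of the paper}
Section~\ref{sec:prelim} fixes terminology. Section~\ref{sec:sums} proves the gap for linear equations. Section~\ref{sec:top} transfers it to graphs, giving Theorems~\ref{thm:K3} and~\ref{thm:main} and Corollary~\ref{cor:circ}. Section~\ref{sec:lat} proves Theorems~\ref{thm:conp} and~\ref{thm:svp}.

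\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and complexes}

Graphs are finite, undirected, and loopless. An \emph{arc} is an ordered pair of adjacent vertices. The cycle $\rel C_k$ has vertex set $\ZZ_k$, with $a$ adjacent to $a\pm1$. For $p\ge2q$, the graph $\rel K_{p/q}$ has vertex set $\ZZ_p$, with $a,b$ adjacent when $b-a\in\{q,\dots,p-q\}$. For odd $k$ we have $\rel C_k\simeq\rel K_{k/((k-1)/2)}$. The number $\chi_c(\rel I)$ is the infimum of $p/q$ over $\rel I\to\rel K_{p/q}$. A graph is \emph{square-free} if it has no subgraph $\rel C_4$.

We use the complex $\Hom(\rel K_2,\rel G)$ as defined in~\cite{KOWZ}. Its vertices are the arcs of $\rel G$. Its faces are the non-empty subsets of those products $U\times V$ that consist of arcs only. Reversing arcs induces an involution $x\mapsto-x$ of its geometric realisation. We identify $\Sphere^1$ with $\RR/2\ZZ$, so a \emph{$\ZZ_2$-map} to $\Sphere^1$ is a continuous map $s$ with $s(-x)=s(x)+1$.

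\subsection{Additive systems and lattices}

\begin{definition}
An \emph{additive system} consists of variables $x_0,x_1,\dots$ and equations of the form $x_a+x_b=x_c$, where indices may repeat. Its \emph{size} is the total number of variables and equations. An \emph{odd solution} is an integer solution with $x_0$ odd. The \emph{height} of a solution is $\max_i|x_i|$.
\end{definition}

Such equations can express zero, by $x_a+x_a=x_a$, and hence also equality. We need one external result on lattices, and only for Theorem~\ref{thm:conp}.

\begin{theorem}[Peikert~\cite{Peikert}]\label{thm:peikert}
There is a constant $c_0$ for which the following promise problem is in \coNP. The input is a coset $\mathcal A$ of a full-rank lattice in $\ZZ^r$, given by a point and a basis, and a number $d>0$. In \textsc{yes}-instances, some $x\in\mathcal A$ has $\|x\|_\infty\le d$. In \textsc{no}-instances, every $x\in\mathcal A$ has $\|x\|_\infty>c_0d\sqrt{r\log(2r)}$.
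\end{theorem}

\section{Power sums}\label{sec:sums}

We reduce from solvability of quadratic equations over $\FF_2$, which is \NP-complete~\cite{GJ}. An instance $\Phi$ has variables $z_1,\dots,z_n$. Putting $z_0=1$, we write each equation as $\sum_{a,b=0}^n e_{ab}z_az_b=0$. By adding unused variables, we assume that $n$ is large and that there are at most $n$ equations.

Fix an even integer $m\ge8$; implicit constants may depend on it. Put
\[
h=n^m,\qquad H=h^m .
\]

\begin{proposition}\label{prop:add}
From $\Phi$ one can compute, in polynomial time, an additive system of size $O(h^{m+3})$ with the following properties.
\begin{enumerate}
\item If $\Phi$ is solvable, the system has an odd solution of height at most $h^2$.
\item If $\Phi$ is not solvable, every odd solution has height at least $\sqrt{H/2}$.
\end{enumerate}
\end{proposition}

We first create a gap in the number of non-zero entries over a finite field, and then turn it into a gap in height.

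\subsection{Sparse solutions}

Let $q$ be the power of two with $2mnh\le q<4mnh$. Let $\EE=\FF_q(\beta)$ be an extension of degree $n$. These fields can be constructed deterministically in polynomial time~\cite{Shoup}. For $\alpha\in\{0,\dots,2h-2\}^m$ and $y\in\FF_q^m$, write
\[
\langle\alpha\rangle=\sum_{i=1}^m\alpha_ih^{i-1},\qquad y^\alpha=\prod_{i=1}^m y_i^{\alpha_i},
\]
with $0^0=1$. For $0\le a,b\le n$ we introduce unknowns $c^{ab}(y)\in\EE$ for $y\in\FF_q^m$, and $s^{ab}_j\in\EE$ for $0\le j\le2H-2$. The superscripts $ab$ and $ba$ denote the same unknown. We impose the following constraints, for all $a,b,\alpha$ and all $0\le j<H$:
\begin{align}
s^{ab}_{\langle\alpha\rangle}&=\textstyle\sum_{y}c^{ab}(y)\,y^\alpha,\label{eq:mom}\\
s^{ab}_{2j}&=(s^{ab}_j)^2,\label{eq:frob}\\
s^{a0}_{j+1}&=\textstyle\sum_{i=1}^n\beta^{i-1}s^{ai}_j,\label{eq:shift}\\
\textstyle\sum_{a,b}e_{ab}s^{ab}_j&=0\quad\text{for each equation $(e_{ab})$ of $\Phi$},\label{eq:quad}\\
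s^{00}_0&=1.\label{eq:one}
\end{align}
Squaring is additive in characteristic two, so these are affine constraints over $\FF_2$. The \emph{support} of a solution is the set of those $y$ for which some $c^{ab}(y)$ is non-zero.

\begin{lemma}\label{lem:sparse-yes}
If $\Phi$ is solvable, then \eqref{eq:mom}--\eqref{eq:one} have a solution with support of size at most $q$.
\end{lemma}

\begin{proof}
Let $z$ solve $\Phi$. Put $w=\sum_{i=1}^nz_i\beta^{i-1}$ and $s^{ab}_j=z_az_bw^j$. This satisfies \eqref{eq:frob}--\eqref{eq:one}.

For $1\le i\le m$, let $Y_i\in\FF_q[X]$ be the polynomial of degree less than $n$ with $Y_i(\beta)=w^{h^{i-1}}$, and let $Y=(Y_1,\dots,Y_m)$. Each polynomial $Y^\alpha$ has degree less than $2mnh\le q$. Let $(\ell_p)_{p\in\FF_q}$ be the Lagrange interpolation basis for the nodes $\FF_q$. Then
\[
w^{\langle\alpha\rangle}=Y(\beta)^\alpha=\sum_{p\in\FF_q}\ell_p(\beta)\,Y(p)^\alpha .
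\]
Hence \eqref{eq:mom} holds with $c^{ab}(y)=z_az_b\sum_{p:\,Y(p)=y}\ell_p(\beta)$. The support lies in $Y(\FF_q)$.
\end{proof}

\begin{lemma}\label{lem:sparse-no}
If \eqref{eq:mom}--\eqref{eq:one} have a solution with support of size $r\le H/2$, then $\Phi$ is solvable.
\end{lemma}

\begin{proof}
For $0\le j<H$, let $\alpha(j)\in\{0,\dots,h-1\}^m$ list the base-$h$ digits of $j$. The $r+1$ functions $y^{\alpha(0)},\dots,y^{\alpha(r)}$ are linearly dependent on the support, say $\sum_i\rho_iy^{\alpha(i)}=0$ there. Multiply by $c^{ab}(y)y^{\alpha(j)}$ and sum over $y$. By \eqref{eq:mom},
\begin{equation}\label{eq:rec}
\sum_{i=0}^r\rho_i\,s^{ab}_{i+j}=0\qquad(0\le j<H).
\end{equation}

Let $\overline\EE$ be the algebraic closure of $\EE$. Put $P(W)=\sum_i\rho_iW^i\ne0$ and $A=\overline\EE[W]/(P)$. On polynomials of degree less than $H$, define an $\overline\EE$-linear functional by $\Lambda^{ab}(W^j)=s^{ab}_j$. By \eqref{eq:rec}, it vanishes on multiples of $P$, so it descends to $A$. Each element of $A$ has a representative $f$ of degree less than $r$, and then $f^2$ and $Wf$ have degree less than $H$. Therefore \eqref{eq:frob}--\eqref{eq:quad} give, for all $f\in A$,
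\begin{equation}\label{eq:fun}
\Lambda^{ab}(f^2)=\Lambda^{ab}(f)^2,\qquad
\Lambda^{a0}(Wf)=\sum_{i=1}^n\beta^{i-1}\Lambda^{ai}(f),\qquad
\sum_{a,b}e_{ab}\Lambda^{ab}(f)=0 .
\end{equation}
Iterating the first identity shows that each $\Lambda^{ab}$ vanishes on nilpotent elements.

By the Chinese remainder theorem, $1\in A$ is a sum of idempotents $u_w$, indexed by the roots $w$ of $P$, such that $(W-w)u_w$ is nilpotent. Since $\Lambda^{00}(1)=1$, we can fix $w$ with $\Lambda^{00}(u_w)\ne0$. Put $x_{ab}=\Lambda^{ab}(u_w)$. The first identity in \eqref{eq:fun} gives $x_{ab}=x_{ab}^2$. So $x_{ab}\in\FF_2$ and $x_{00}=1$. The second identity gives
\[
w\,x_{a0}=\sum_{i=1}^n\beta^{i-1}x_{ai}\qquad(0\le a\le n).
\]
Taking $a=0$ yields $w=\sum_i\beta^{i-1}x_{0i}$. Substitute this back. The elements $\beta^{i-1}$ are linearly independent over $\FF_2$, so $x_{ai}=x_{a0}x_{0i}$ for $i\ge1$. The same is trivially true for $i=0$. By the third identity, $z_a=x_{a0}$ solves $\Phi$.
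\end{proof}

\subsection{Proof of Proposition~\ref{prop:add}}

Represent elements of $\EE$ by $n\log_2q\le n^2$ bits, in a basis over $\FF_2$. Addition, squaring, and multiplication by a constant each take $O(n^4)$ XOR gates.

For fixed $a,b$, compute the right-hand sides of \eqref{eq:mom} by summing out $y_1,\dots,y_m$ in turn, replacing the index $y_i$ with $\alpha_i$ at step $i$. Each intermediate table has at most $q^m$ entries, and each entry is a sum of $q$ terms. This takes $O(q^{m+1})$ field operations. The remaining constraints take $O(n^3H)$ operations in total. So the constraints are described by XOR gates, equalities, and the constants $0,1$, numbering
\[
O(n^7q^{m+1})=O(n^{m+8}h^{m+1})=O(h^{m+3}).
\]
Introduce an integer variable for every bit and gate, and use $x_0$ for the constant $1$. Replace each gate $z=x\oplus y$ by the equations $x+y=u$, $v+v=v'$, and $z+v'=u$, with new variables $u,v,v'$. Any odd solution, reduced modulo two, solves \eqref{eq:mom}--\eqref{eq:one}. Conversely, any solution of \eqref{eq:mom}--\eqref{eq:one}, written with bits $0,1$, extends to an odd solution of height at most two.

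Let $\xi$ be the vector of variables for the bits of all the $c^{ab}(y)$. Pad it with zeros so that its length $M_0=O(n^4q^m)$ is a power of two. Add variables and equations that compute its Walsh--Hadamard transform $\widehat\xi$ over $\ZZ$, by the usual $O(M_0\log M_0)$ steps $(x,y)\mapsto(x+y,x-y)$. The size remains $O(h^{m+3})$. Every new variable is a combination of entries of $\xi$ with coefficients in $\{0,\pm1\}$. Also $\|\widehat\xi\|_2^2=M_0\|\xi\|_2^2$, and hence $\|\widehat\xi\|_\infty\ge\|\xi\|_2$.

If $\Phi$ is solvable, Lemma~\ref{lem:sparse-yes} gives a solution in which $\xi$ is a $0/1$ vector with at most $(n+1)^2n^2q=O(n^5h)$ ones. Its height is at most $h^2$ for large $n$. If $\Phi$ is not solvable, then by Lemma~\ref{lem:sparse-no} every odd solution has more than $H/2$ odd entries in $\xi$. Thus $\|\widehat\xi\|_\infty\ge\sqrt{H/2}$.\qed

\section{Topology}\label{sec:top}

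\subsection{Winding forms}

As in~\cite{KOWZ}, we read integers off a colouring by means of winding numbers. It is convenient to compute them arc by arc.

\begin{definition}
A \emph{winding form} on $\rel G$ is a real function $\omega$ on arcs, with $\omega(v,u)=-\omega(u,v)$, such that
\begin{enumerate}
\item its sum along any closed walk is an integer of the same parity as the length of the walk, and
\item its sum along any closed walk of length four is zero.
\end{enumerate}
We write $\|\omega\|$ for the maximum of $|\omega|$.
\end{definition}

\begin{example}\label{ex:forms}
On $\rel K_{p/q}$ with $p/q<4$, put $\omega(a,b)=2\tau-1$, where $\tau$ is the fractional part of $(b-a)/p$. The values $\tau$ sum to an integer along a closed walk, which gives (1). Moreover $\|\omega\|\le1-2q/p<1/2$. So the sum in (2) is an even integer of absolute value less than two. This covers $\rel K_3$.

On a square-free graph, orient the edges arbitrarily and put $\omega=\pm1$ accordingly. Condition (1) is clear. Condition (2) holds because a closed walk $a,b,c,d$ has $a=c$ or $b=d$, so its terms cancel.
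\end{example}

\begin{lemma}\label{lem:form}
If $|\Hom(\rel K_2,\rel G)|$ has a $\ZZ_2$-map $s$ to $\Sphere^1$, then $\rel G$ has a winding form.
\end{lemma}

\begin{proof}
The arcs leaving a non-isolated vertex $v$ form a face. Let $s_v$ be a continuous real lift of $s$ on this simplex. Put $\omega(u,v)=s_u(u,v)-s_v(v,u)$. This is antisymmetric. It is an odd integer because $s$ is a $\ZZ_2$-map, which gives (1).

Let $a,b,c,d$ be a closed walk. Then $\sigma=\{a,c\}\times\{b,d\}$ is a face. Let $t$ be a real lift of $s$ on $\sigma$, so that $x\mapsto t(-x)+1$ is a lift on $-\sigma$. Two lifts on a segment differ by a constant. Hence
\begin{align*}
s_a(a,b)-s_a(a,d)&=t(a,b)-t(a,d),& s_b(b,c)-s_b(b,a)&=t(c,b)-t(a,b),\\
s_c(c,d)-s_c(c,b)&=t(c,d)-t(c,b),& s_d(d,a)-s_d(d,c)&=t(a,d)-t(c,d).
\end{align*}
The left-hand sides add up to the sum of $\omega$ along the walk. The right-hand sides add up to zero.
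\end{proof}

\subsection{From equations to graphs}

\begin{lemma}\label{lem:graph}
Given an additive system of size $M$ and odd integers $B\ge1$ and $k\ge3$, one can construct, in time polynomial in $MkB$, a graph $\rel I$ on $O(Mk^2B^2)$ vertices with the following properties.
\begin{enumerate}
\item If the system has an odd solution of height at most $B$, then $\rel I\to\rel C_k$.
\item If $\rel I$ maps to a graph with a winding form $\omega$, then the system has an odd solution of height at most $kB\|\omega\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L=kB$. Take a cycle of length $L$ for $x_0$ and a cycle of length $2L$ for every other variable. These cycles share one vertex $o$ and are otherwise disjoint. Let $\gamma_i$ be the closed walk of length $2L$ from $o$ that goes around the cycle of $x_i$, twice if $i=0$ and once otherwise.

Define a disc $\rel D$ as follows. Take the cylindrical grid on $\ZZ_{6L}\times\{0,\dots,3L\}$, and add a hub adjacent to $(i,3L)$ for all even $i$. The \emph{boundary} is the cycle $\ZZ_{6L}\times\{0\}$. The graph $\rel D$ is bipartite, and its oriented boundary is a sum of oriented 4-cycles. Distances between boundary vertices are the same in $\rel D$ as in the boundary. Indeed, a path through the hub has length more than $6L$, and any other path projects to the boundary without getting longer.

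For each equation $x_a+x_b=x_c$, glue a new copy of $\rel D$ along the closed walk $\gamma_a\gamma_b\gamma_c^{-1}$. The result is $\rel I$.

(1) Map $o$ to $0\in\ZZ_k$. Map each cycle to $\rel C_k$ so that the steps $\pm1$ along $\gamma_i$ add up to $2kx_i$. This is possible because $|kx_i|\le L$ and because $kx_0$ and $L$ are both odd. The steps along the boundary of each disc then add up to zero. So the map on this boundary lifts to an integer function $F$ whose values on adjacent vertices differ by one. For $v$ in the disc, put
\[
F'(v)=\min_{u\text{ on the boundary}}\bigl(F(u)+\dist_{\rel D}(u,v)\bigr).
\]
This extends $F$, since the disc does not shorten boundary distances. Along an edge, $F'$ changes by at most one. It also changes parity, since $\rel D$ is bipartite. Reducing modulo $k$ gives a homomorphism on each disc, and hence on $\rel I$.

(2) Let $x_i$ be half the sum of $\omega$ along the image of $\gamma_i$. This is an integer, and $|x_i|\le L\|\omega\|$. The number $x_0$ is the sum of $\omega$ along a closed walk of odd length $L$, so it is odd. The boundary of each disc is a sum of closed walks of length four, so $x_a+x_b-x_c=0$ for each equation.
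\end{proof}

\subsection{Proofs of Theorems~\ref{thm:K3} and~\ref{thm:main} and Corollary~\ref{cor:circ}}

Choose an even $m\ge8$ with
\[
\frac{m/2-3}{2m+1}>\frac14-\varepsilon .
\]
Given $\Phi$, construct the system of Proposition~\ref{prop:add}. Apply Lemma~\ref{lem:graph}, taking for $B$ the odd member of $\{h^2,h^2+1\}$ and for $k$ the largest odd integer not exceeding $h^{m/2-3}$. Then $kB\le2h^{m/2-1}$, and $\rel I$ has $N=O(h^{2m+1})$ vertices. So the construction takes polynomial time, and $k\ge N^{1/4-\varepsilon}$ for large $n$.

If $\Phi$ is solvable, then $\rel I\to\rel C_k$. Conversely, suppose that $\rel I$ maps to a graph with a winding form satisfying $\|\omega\|\le h/4$. Then the system has an odd solution of height at most $h^{m/2}/2<\sqrt{H/2}$, so $\Phi$ is solvable.

By Lemma~\ref{lem:form}, a fixed graph $\rel G$ as in Theorem~\ref{thm:kowz} has such a form once $n$ is large. This proves Theorem~\ref{thm:main}. All graphs in Example~\ref{ex:forms} have forms with $\|\omega\|\le1$. This proves Theorem~\ref{thm:K3}. It also proves Corollary~\ref{cor:circ}, on using $\varepsilon/2$ in place of $\varepsilon$ and noting that $\rel I\to\rel C_k$ implies $\chi_c(\rel I)\le2+2/(k-1)$.\qed

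\section{Lattices}\label{sec:lat}

Fix the length $g$ of an odd cycle in $\rel G$; implicit constants may depend on $g$. The following proposition is a converse to Lemma~\ref{lem:graph}, up to logarithmic factors.

\begin{proposition}\label{prop:compress}
Let $N$ be large and let $k$ be an integer with $N^{1/4}\le k\le N$. Let $\rel I$ be an $N$-vertex graph with no odd cycle shorter than $k$. In polynomial time one can compute a set $\mathcal A\subseteq\ZZ^r$, either empty or a coset of a full-rank lattice, and a number $\delta$, such that
\[
r=O(N\log^3N/k^2),\qquad \delta=\Omega(k/\log^2N),
\]
and the following hold.
\begin{enumerate}
\item If $\rel I\to\rel C_\ell$ for an odd $\ell\ge k$, then some $x\in\mathcal A$ has $\|x\|_\infty\le2$.
\item If some $x\in\mathcal A$ has $\|x\|_\infty\le\delta$, or if $r=0$, then $\rel I\to\rel C_g$.
\end{enumerate}
\end{proposition}

We will cut $\rel I$ into bipartite pieces along a small separator. Only the places where the separator is dense contribute coordinates to the lattice. Elsewhere, colourings of the pieces can always be joined. The construction uses ball growing~\cite{Awerbuch} and greedy spanners~\cite{ADDJS}. The use of a small separator is in the spirit of Papasoglu's work on Urysohn width~\cite{Pap}.

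\subsection{From graphs to lattices}

Distances are measured in $\rel I$ unless stated otherwise. Put
\[
\lambda=2\lceil\log_2N\rceil,\qquad
t=\Bigl\lfloor\frac{k-1}{72(2g+5)\lambda}\Bigr\rfloor,\qquad
R=(2g+5)t,\qquad \delta=\frac{t}{2g\lambda}.
\]
Then $t\ge1$, both $t$ and $R$ are $\Theta(k/\log N)$, and $72R\lambda<k$. In particular, every closed walk of length at most $72R\lambda$ is even, and every ball of radius $R$ induces a bipartite graph.

\subsubsection*{Clusters}
Repeat the following until no vertices remain. Pick a vertex, and let $B_j$ be the ball of radius $j$ around it in the remaining graph. Choose $j<R$ with $|B_{j+1}|\le N^{1/R}|B_j|$. Such a $j$ exists, as otherwise $|B_R|>N$. Call $B_{j+1}$ a \emph{cluster}, add $B_{j+1}\setminus B_j$ to a set $S$, and delete the cluster.

Each cluster is bipartite and lies in a ball of radius $R$. Every edge between different clusters has an end in $S$, namely its end in the earlier cluster. Moreover,
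\[
|S|\le(1-N^{-1/R})N\le N\ln N/R .
\]

\subsubsection*{The core}
Call $v\in S$ \emph{heavy} if more than $t$ vertices of $S$ lie within distance $4R$ of it, and \emph{light} otherwise. Let $Z$ be a maximal set of heavy vertices at pairwise distances greater than $8R$. The balls of radius $4R$ around them are disjoint, so
\[
|Z|\le|S|/t=O(N\log^3N/k^2).
\]
The \emph{core} $T$ is the union of the clusters that contain a heavy vertex or a neighbour of one. For each $v\in T$, choose $\pi(v)\in Z$ within distance $2R+1+8R\le11R$. Note that an edge with no light end lies inside $T$ or inside one cluster.

\subsubsection*{The coset}
Call $z,z'\in Z$ \emph{close} if $\dist(z,z')\le24R$. Build a graph $\Gamma$ on $Z$ by going through the close pairs of distinct vertices. Add a pair as an edge unless it is already joined in $\Gamma$ by a path with at most $\lambda$ edges. Then $\Gamma$ has no cycle of length at most $\lambda$. A subgraph of minimum degree at least three would therefore have at least $1+3(2^{\lambda/2}-1)>N$ vertices. So there is no such subgraph, and $\Gamma$ has $r\le2|Z|$ edges. Orient them arbitrarily, and use them to index the coordinates of $\ZZ^r$.

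For every close pair $(z,z')$, fix a path in $\Gamma$ from $z$ to $z'$ with at most $\lambda$ edges. Use the reverse path for $(z',z)$, and the trivial path if $z=z'$. For $x\in\ZZ^r$, let $a_x(z,z')$ be the sum of $x$ along this path, with signs given by the orientation. Let $\mathcal A$ consist of all $x$ such that
\begin{align}
x_{zz'}&\equiv\dist(z,z')\pmod 2&&\text{for each edge $zz'$ of $\Gamma$},\label{eq:par}\\
a_x(z,z')+a_x(z',z'')+a_x(z'',z)&\equiv0\pmod N&&\text{for pairwise close $z,z',z''$}.\label{eq:tri}
\end{align}
This set is empty or a coset of a lattice containing $2N\ZZ^r$. We can decide which, and find a point and a basis, in polynomial time~\cite[Chapter 5]{Schrijver}. If $r=0$, the conditions hold trivially, and $\mathcal A$ contains the zero vector.

\begin{proof}[Proof of Proposition~\ref{prop:compress}(1)]
Let $f\colon\rel I\to\rel C_\ell$, with values written in $\{0,\dots,\ell-1\}$. Let $b(v)\in\{0,1\}$ be the parity of $f(v)$. For an oriented edge $zz'$ of $\Gamma$, fix a shortest path from $z$ to $z'$ in $\rel I$. Let $\sigma_{zz'}$ be the sum of the steps $\pm1$ made by $f$ along it, and put
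\[
x_{zz'}=\frac{\sigma_{zz'}-f(z')+f(z)}{\ell}+b(z')-b(z).
\]
The fraction is an integer of absolute value less than two, so $|x_{zz'}|\le2$. Since $\ell$ is odd, $x_{zz'}\equiv\sigma_{zz'}\equiv\dist(z,z')$ modulo two.

In the left-hand side of \eqref{eq:tri}, the terms with $f$ and $b$ cancel. What remains is $1/\ell$ times the sum of the steps along a closed walk of length at most $72R\lambda<\ell$. This is an integer of absolute value less than one, so it is zero.
\end{proof}

\subsection{From short vectors to colourings}

Let $U$ be the set of vertices within distance $g+1$ of a light vertex. Give an edge \emph{cost} zero if both its ends lie in $U$, and cost one otherwise. Light vertices are too sparse to provide significant shortcuts.

\begin{lemma}\label{lem:travel}
A walk of total cost at most $t$ stays at distance less than $R$ from its first vertex $v$.
\end{lemma}

\begin{proof}
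Suppose not. Then for each $0\le j<R$, the walk has an edge from distance $j$ to distance $j+1$ from $v$. If this edge has cost zero, there is a light vertex $s$ with $|\dist(v,s)-j|\le g+1$. All such vertices $s$ lie within distance $2R$ of $v$, and so within distance $4R$ of each other. As they are light, there are at most $t$ of them. Each accounts for at most $2g+3$ values of $j$. Hence $R\le t+(2g+3)t$, contrary to the choice of $R$.
\end{proof}

For a map $\phi$ from vertices to $\RR/2\ZZ$, the \emph{defect} of an edge $uv$ is the distance from $\phi(v)-\phi(u)$ to $1$ in $\RR/2\ZZ$. Suppose that all defects are at most $1/g$. Then $v\mapsto\lfloor g\phi(v)/2\rfloor\bmod g$ changes by $(g-1)/2$ or $(g+1)/2$ along each edge, so the graph maps to $\rel C_g$.

\begin{proof}[Proof of Proposition~\ref{prop:compress}(2)]
Let $x\in\mathcal A$ have $\|x\|_\infty\le\delta$, and write $a=a_x$. Then $|a|\le t/(2g)<N/3$, so \eqref{eq:tri} holds as an equation over $\ZZ$.

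We first colour the core so that the defect of each edge is at most $1/g$ times its cost. For $v\in T$, let $p(v)\in\{0,1\}$ be the parity of $\dist(v,\pi(v))$. For an arc inside $T$, put
\[
\omega(u,v)=a(\pi(u),\pi(v))+p(v)-p(u).
\]
By \eqref{eq:par}, $\omega(u,v)+1$ has the parity of a closed walk through $u,\pi(u),\pi(v),v$ of length at most $22R+24R\lambda+1$. This walk is even, so $\omega(u,v)$ is odd.

Consider a walk $v_0,\dots,v_j$ in $T$ of cost at most $t$. By Lemma~\ref{lem:travel}, the vertices $\pi(v_i)$ are at pairwise distances at most $11R+2R+11R$, so they are pairwise close. By \eqref{eq:tri},
\[
\sum_{i<j}a(\pi(v_i),\pi(v_{i+1}))=a(\pi(v_0),\pi(v_j)).
\]
Now take a closed walk in $T$ of cost $\nu$, and sum $\omega$ along it. The terms with $p$ cancel. If $\nu\le t$, the sum is zero by the last display. Otherwise, cut the walk into $\lceil\nu/t\rceil\le2\nu/t$ pieces of cost at most $t$. In both cases the sum has absolute value at most
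\[
\frac{2\nu}{t}\cdot\frac{t}{2g}=\frac\nu g .
\]
So the arc weights $\omega(u,v)+\operatorname{cost}(uv)/g$ admit no negative closed walk. Shortest paths from an added source then give $\psi\colon T\to\RR$ with $\psi(v)-\psi(u)\le\omega(u,v)+\operatorname{cost}(uv)/g$ for all arcs. Applying this in both directions, we get
\[
|\psi(v)-\psi(u)-\omega(u,v)|\le\operatorname{cost}(uv)/g .
\]
As $\omega$ is odd, $\phi=\psi\bmod 2$ is the required colouring of the core.

Extend $\phi$ by a proper 2-colouring, with values $0,1$, of each cluster outside the core. Every edge with no light end now has defect at most $1/g$ times its cost. It remains to repair the edges with a light end.

By Lemma~\ref{lem:travel}, each component of the graph induced on $U$ lies in a ball of radius $R$. So this graph has a proper colouring $\chi\colon U\to\{0,1\}$. For $v\in U$, write $\phi(v)=\chi(v)+\theta(v)$ in $\RR/2\ZZ$, with $\theta(v)\in[-1,1)$. Let $d(v)$ be the distance from $v$ to the nearest light vertex. Put
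\[
\phi'(v)=\chi(v)+\frac{\max\{0,d(v)-1\}}{g}\,\theta(v)\quad(v\in U),\qquad
\phi'(v)=\phi(v)\quad(v\notin U).
\]
There are three kinds of edges.
\begin{itemize}
\item If an edge has a light end, then $\phi'=\chi$ at both ends, so the new defect is zero.
\item Any other edge inside $U$ had defect zero, so $\theta$ is the same at its two ends. Its new defect is at most $|\theta|/g\le1/g$.
\item If an edge has an end outside $U$, then each of its ends lies outside $U$ or has $d=g+1$. So its defect is unchanged.
\end{itemize}
All defects of $\phi'$ are at most $1/g$, and therefore $\rel I\to\rel C_g$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conp}}

Inputs of bounded size and bipartite inputs can be decided directly. For any other input $\rel I$, compute an integer $k$ between $\frac c2N^{1/4}\log^2N$ and $cN^{1/4}\log^2N$. An odd cycle shorter than $k$ can be detected in polynomial time, and it shows that $\rel I$ is not a \textsc{yes}-instance. If there is none, then $k\le N$, and we apply Proposition~\ref{prop:compress}. If $\mathcal A$ is empty, $\rel I$ is not a \textsc{yes}-instance. If $r=0$, it is not a \textsc{no}-instance.

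In the remaining case,
\[
\sqrt{r\log(2r)}=O(\sqrt N\log^2N/k)\qquad\text{and}\qquad\delta=\Omega(k/\log^2N).
\]
So $\delta\ge2c_0\sqrt{r\log(2r)}$ if $c$ is large enough. For a \textsc{yes}-instance, $\mathcal A$ has a vector of norm at most two. A \textsc{no}-instance does not map to $\rel C_g$, so all vectors in $\mathcal A$ have norm greater than $\delta$. Theorem~\ref{thm:peikert} with $d=2$ completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:svp}}

(1) The input consists of an integer matrix $Q$ with linearly independent columns and a positive integer $d$, of total length $s$. We must accept if some non-zero vector $v=Qy$, with $y$ integral, has $\|v\|_\infty\le d$. We must reject if all such vectors have norm greater than $s^cd$, for a constant $c$ of our choice. At this level of approximation, the choice between $\ell_\infty$ and $\ell_2$ is immaterial.

As observed in~\cite{GMSS}, a shortest vector has an odd coefficient $y_i$, since otherwise it could be halved. We build one additive system for each $i$.

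Write each entry of $v$ as $\sum_j2^jv_{(j)}$, with $\lfloor\log_2d\rfloor+1$ digit variables. Do the same for $y$ with $s^{O(1)}$ digits, which suffices by Cramer's rule when $\|v\|_\infty\le d$. Let $x_0$ be the lowest digit of $y_i$. After expanding the entries of $Q$ in binary, each row of $v=Qy$ reads $\sum_{j=0}^J2^jt_j=0$. Here $J=s^{O(1)}$, and each $t_j$ is a signed sum of $s^{O(1)}$ digits. This equation holds if and only if there are integer carries with
\[
\kappa_0=\kappa_{J+1}=0,\qquad t_j+\kappa_j=2\kappa_{j+1}\quad(0\le j\le J).
\]
Such carries have absolute value at most $\max_j|t_j|$. With extra variables for partial sums, we obtain an additive system of size $M=s^{O(1)}$.

If there is a non-zero vector of norm at most $d$, we can use digits in $\{0,\pm1\}$. Then one of the systems has an odd solution of height at most $B$, for an odd $B=s^{O(1)}$. Conversely, an odd solution of height $A$ to any of the systems gives a non-zero lattice vector of norm at most $2Ad$.

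Apply Lemma~\ref{lem:graph} to each system. The graphs have $N=O(MB^2k^2)$ vertices, so we can choose an odd $k=s^{O(1)}$ with $k\ge N^{1/2-\varepsilon}$. In the accepting case, one of the graphs maps to $\rel C_k$. If any of them maps to $\rel G$, there is a non-zero vector of norm at most $2kB\|\omega\|d=s^{O(1)}d$, where $\omega$ comes from Lemma~\ref{lem:form}. So it suffices to run the assumed algorithm on each graph.

(2) We may assume that the graph is not bipartite and, by increasing $c$, that $N$ is large. Apply Proposition~\ref{prop:compress} with $k$ equal to the length of a shortest odd cycle. For large $c$, the bound on $r$ forces $r=0$. Hence the graph maps to $\rel C_g$, and so to $\rel G$.\qed

\section{Conclusion}

For every target in Theorem~\ref{thm:kowz}, the problem $\PCSP(\rel C_{N^\alpha},\rel G)$ has three regimes. It is \NP-hard for $0<\alpha<1/4$. For $1/4<\alpha<1/2$, it lies in both \NP{} and \coNP, yet is at least as hard as a polynomial approximation of the shortest vector. For $\alpha>1/2$, it is solved by finding a shortest odd cycle. We have not decided what happens at the two critical exponents.

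Our hardness proof needs a winding form, so it says nothing about $\rel K_4$ or larger cliques, although Theorem~\ref{thm:conp} applies to them. We leave open the characterisation of all targets $\rel G$ for which \NP-hardness persists for cycles of polynomial length.

\begin{thebibliography}{99}

\bibitem{AR} D.~Aharonov and O.~Regev. Lattice problems in NP $\cap$ coNP. \emph{J. ACM} 52, 2005.

\bibitem{ADDJS} I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph, and J.~Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.} 9, 1993.

\bibitem{AFOTW} S.~Avvakumov, M.~Filakovsk\'y, J.~Opr\v{s}al, G.~Tasinato, and U.~Wagner. Hardness of 4-colouring $G$-colourable graphs. \emph{STOC}, 2025. arXiv:2504.07592.

\bibitem{Awerbuch} B.~Awerbuch. Complexity of network synchronization. \emph{J. ACM} 32, 1985.

\bibitem{BK} L.~Barto and M.~Kozik. Combinatorial gap theorem and reductions between promise CSPs. \emph{SODA}, 2022.

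\bibitem{BG} J.~Brakensiek and V.~Guruswami. Promise constraint satisfaction: structure theory and a symmetric Boolean dichotomy. \emph{SODA}, 2018.

\bibitem{Dinur} I.~Dinur. Approximating SVP$_\infty$ to within almost-polynomial factors is NP-hard. \emph{Theoret. Comput. Sci.} 285, 2002.

\bibitem{FMW} Y.~Fei, D.~Minzer, and S.~Wang. On the hardness of 4-to-1 games with perfect completeness. arXiv:2610.12378, 2026.

\bibitem{GJ} M.~R. Garey and D.~S. Johnson. \emph{Computers and Intractability}. Freeman, 1979.

\bibitem{GMSS} O.~Goldreich, D.~Micciancio, S.~Safra, and J.-P. Seifert. Approximating shortest lattice vectors is not harder than approximating closest lattice vectors. \emph{Inform. Process. Lett.} 71, 1999.

\bibitem{KST} H.~A. Kierstead, E.~Szemer\'edi, and W.~T. Trotter. On coloring graphs with locally small chromatic number. \emph{Combinatorica} 4, 1984.

\bibitem{KOWZ} A.~Krokhin, J.~Opr\v{s}al, M.~Wrochna, and S.~\v{Z}ivn\'y. Topology and adjunction in promise constraint satisfaction. \emph{SIAM J. Comput.} 52, 2023. arXiv:2003.11351.

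\bibitem{OAI1} OpenAI. Hardness of finding large independent sets in three-colorable graphs. Preprint, github.com/openai/math, 2026.

\bibitem{OAI2} OpenAI. Manuscript on polynomial-factor hardness of the closest vector problem, 2026. (Cited from memory for its method; no result of it is used here.)

\bibitem{Pap} P.~Papasoglu. Uryson width and volume. \emph{Geom. Funct. Anal.} 30, 2020.

\bibitem{PV} F.~Parvaresh and A.~Vardy. Correcting errors beyond the Guruswami--Sudan radius in polynomial time. \emph{FOCS}, 2005.

\bibitem{Peikert} C.~Peikert. Limits on the hardness of lattice problems in $\ell_p$ norms. \emph{Comput. Complexity} 17, 2008.

\bibitem{Schrijver} A.~Schrijver. \emph{Theory of Linear and Integer Programming}. Wiley, 1986.

\bibitem{Shoup} V.~Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.} 54, 1990.

\end{thebibliography}

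\end{document}
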